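\documentclass[oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}
\newtheorem{situation}[equation]{Situation}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Pair}{Pair}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\DT}{DT}
\DeclareMathOperator{\GW}{GW}
\newcommand{\exc}{\mathrm{exc}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
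\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\II}{\mathbb I}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\sS}{\mathsf S}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\rr}{\bar r}
\newcommand{\into}{\hookrightarrow}
\newcommand{\onto}{\twoheadrightarrow}

\begin{document}
\title{Donaldson-Thomas Invariants and Weyl Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a smooth projective Calabi-Yau threefold with a birational contraction whose fibres have dimension at most one. We prove that its Donaldson-Thomas series, divided by the exceptional part, is a rational function in each degree over the base, and that this function is invariant under the Weyl group of the contraction. Nothing is assumed about the exceptional divisors. For an extremal contraction of a divisor to a curve, we show that the Gopakumar-Vafa invariants are symmetric term by term if and only if the curve has positive genus.
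\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A basic question about curve counting on a Calabi-Yau threefold is what happens across a wall of the K\"ahler cone. If the wall contracts finitely many curves, one flops them, and the answer is the flop formula of Toda and Calabrese \cite{To13,Cal}. If it contracts a divisor to a curve, there is no new variety on the other side. String theory predicts a symmetry instead: the invariants should be preserved by a Weyl group \cite{KMP,KlM}. In this paper we prove this for all such contractions.

Let $Y$ be a Calabi-Yau threefold and $f\colon Y\to X$ a birational morphism onto a normal projective variety, with fibres of dimension at most one. Each prime exceptional divisor $E$ maps onto a curve. Let $\ell_E\in N_1(Y)$ be the class of a connected component of a general fibre of $E\to f(E)$. One has $E\cdot\ell_E=-2$, so that
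\[
s_E(\beta)=\beta+(E\cdot\beta)\,\ell_E
\]
is a reflection of $N_1(Y)$. These reflections generate the \emph{Weyl group} $W$ of $f$. It is the product, over the singular curves of $X$, of the Weyl groups of the transverse ADE singularities, folded by monodromy.

The Donaldson-Thomas (DT) number $\DT_Y(\beta,n)$ is the Euler characteristic, weighted by Behrend's function \cite{Beh}, of the Hilbert scheme of subschemes $Z\subset Y$ with $[Z]=\beta$ and $\chi(\OO_Z)=n$. Put
\[
\DT(Y)=\sum_{\beta,n}\DT_Y(\beta,n)z^\beta q^n,\qquad
\DT_{\exc}(Y/X)=\sum_{f_*\beta=0,\ n}\DT_Y(\beta,n)z^\beta q^n .
\]
Let $H$ be the pullback of a very ample divisor on $X$, and write
\[
\sZ(Y/X):=\frac{\DT(Y)}{\DT_{\exc}(Y/X)}=\sum_{h\ge0}\sZ_h(Y/X),
\]
where $\sZ_h$ collects the terms with $H\cdot\beta=h$. We call a formal series $S$ \emph{rational} if $DS$ is a Laurent polynomial for some non-zero Laurent polynomial $D$. Its \emph{sum} is then the rational function $(DS)/D$, which does not depend on the denominator $D$.

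\begin{main}\label{thmA}
Each series $\sZ_h(Y/X)$ is rational. Its denominator can be taken to be a product of binomials $1-z^\beta q^n$, with $\beta$ in the lattice spanned by the $\ell_E$. Its sum is invariant under $z^\beta\mapsto z^{w\beta}$ for all $w\in W$.
\end{main}

Rationality and Weyl symmetry follow for the Gromov-Witten and Gopakumar-Vafa series of each genus (Corollary \ref{cor:gw}). One may ask whether the symmetry already holds for the individual Gopakumar-Vafa invariants $n_{g,\beta}$. Our second result decides this.

\begin{main}\label{thmB}
Suppose that $f$ is extremal and contracts a divisor $E$ to a curve $C$. The following are equivalent.
\begin{enumerate}
\item The curve $C$ has positive genus.
\item For each $h>0$, only finitely many classes $\beta$ with $H\cdot\beta=h$ have $n_{g,\beta}\neq0$ for some $g$.
\item One has $n_{g,\beta}=n_{g,s_E(\beta)}$ for all $g$ and all $\beta$ with $H\cdot\beta>0$.
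\end{enumerate}
\end{main}

The proof of Theorem \ref{thmA} uses Bridgeland's perverse coherent sheaves \cite{Br02}. After some flops, $s_E$ lifts to an autoequivalence which fixes $\OO_Y$ and changes the perversity. The difficulty is that it turns curves into complexes supported on surfaces, so that infinitely many walls separate ideal sheaves from their images. We cross all these walls at once. The outcome is an expression for $\sZ_h$ as a finite sum of quasi-polynomial series over orthants. The summands are determined by the abelian category, and the variety $Y$ enters only through the choice of the orthants. Changing an orthant does not change the sum.

The closest earlier result is due to Buelles and Moreira \cite{BM}. They prove rationality and the functional equation for one reflection, when $E$ is a $\PP^1$-bundle over a smooth curve.\footnote{They ask only for a nef class supporting the ruling, rather than for a contraction.} Bryan and Pietromonaco \cite{BP} apply this to local orbifolds of type $A_N$. Beentjes, Calabrese and Rennemo \cite{BCR} prove rationality, and a symmetry under duality, when $Y$ is the McKay resolution of a hard Lefschetz orbifold. Theorem \ref{thmA} needs neither a ruling nor an orbifold. It allows singular fibres, singular or non-normal divisors, and arbitrary compound Du Val points on $X$, and it treats all the exceptional variables together. In particular it covers every wall of type III. It answers, for these autoequivalences, Toda's question \cite{To16} of how derived symmetries constrain curve counts.

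We borrow several ideas. Pairs attached to a torsion pair, and the principle that quasi-polynomial wall-crossing re-expands a rational function, come from \cite{BCR}, building on Toda \cite{To10}. Hall algebra identities for perverse coherent sheaves appear in \cite{Cal}. The quotient $\sZ(Y/X)$ was interpreted as a count of pairs by Bryan and Steinberg \cite{BS}. The positive genus half of Theorem \ref{thmB} rests on a deformation argument of Wilson \cite{Wi92,Wi99}. The genus zero half shows that termwise symmetry always fails over a rational curve, however many singular fibres there are. Theorem \ref{thmB} is thus an all-genus counterpart of the distinction between stable and unstable Weyl reflections in \cite{GHMMR}, which is drawn using genus zero invariants.

\subsubsection*{Outline}
Section \ref{sec:contr} sets up the categories and lifts the reflections to derived equivalences. Section \ref{sec:hall} collects what we need about Hall algebras. Section \ref{sec:id} proves Theorem \ref{thmA}, and Section \ref{sec:poles} proves Theorem \ref{thmB}.

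\subsubsection*{Conventions}
We work over $\CC$. A \emph{Calabi-Yau threefold} is a smooth projective threefold $Y$ with $\omega_Y\cong\OO_Y$ and $H^1(Y,\OO_Y)=0$. We write $D(Y)$ for the bounded derived category, $\cH^i$ for cohomology sheaves, and $N_1(Y)$ for integral one-cycles modulo numerical equivalence. Classes of objects are taken in the numerical Grothendieck group, whose group ring has monomials $x^v$. The class with Chern character $(0,0,\beta,n)$ is written $(\beta,n)$, and $x^{(\beta,n)}=z^\beta q^n$. The words \emph{open}, \emph{constructible} and \emph{bounded} refer to Lieblich's stack of complexes \cite{Lie}. The symbol $\II(\cdot)$ is $1$ or $0$ according as its argument is true or false.

\section{Contractions}\label{sec:contr}

We work in the following setup.

\begin{situation}\label{sit}
The variety $Y$ is a Calabi-Yau threefold. The morphism $f\colon Y\to X$ is birational, $X$ is normal and projective, and the fibres of $f$ have dimension at most one. The divisor $H$ is the pullback of a very ample divisor on $X$.
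\end{situation}

It follows that $X$ has Gorenstein canonical singularities, that $f$ is crepant and that $Rf_*\OO_Y=\OO_X$.

\subsection{Perverse Coherent Sheaves}
Let $\cN$ be the category of sheaves $N$ on $Y$ with $Rf_*N=0$. For $p\in\{-1,0\}$, the category $\Per={}^p\!\Per(Y/X)$ consists of the $F\in D(Y)$ such that $Rf_*F$ is a sheaf and, for all $N\in\cN$,
\begin{equation}\label{eq:per}
\Hom(F,N[k])=0\ \text{ for }k<-p,\qquad \Hom(N[k],F)=0\ \text{ for }k>-p.
\end{equation}
The perversity is arbitrary unless we say otherwise. We use the following facts from \cite[\S3]{Br02} and \cite[\S3]{VdB}.
\begin{itemize}
\item The category $\Per=\langle\cV[1],\cU\rangle$ is the tilt of $\Coh(Y)$ at a torsion pair $(\cU,\cV)$. Here $R^1f_*$ vanishes on $\cU$, $f_*$ vanishes on $\cV$, and $\OO_Y\in\cU$.
\item There is a vector bundle $\cP\in\Per$, having $\OO_Y$ as a summand, such that $\Pi=Rf_*(\cP^\vee\otimes-)$ is an equivalence of $D(Y)$ with the derived category of coherent modules over $\cA=f_*\mathcal{E}nd(\cP)$. It is local over $X$ and identifies $\Per$ with $\Coh(\cA)$. In particular $\Per$ is noetherian.
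\end{itemize}

Let $\cC_0\subset\cC\subset\Per$ consist of the objects $F$ for which $\Pi F$ has support of dimension at most $0$ and at most $1$, respectively. Note that $\cV[1]\subset\cC$. An object of $\cC$ is \emph{pure} if it has no non-zero subobject in $\cC_0$. Let $\Gamma$ be the group generated by the classes of objects of $\cC$, and let $T=-\otimes\OO_Y(H)$.

\begin{lem}\label{lem:T}
An object $F\in\Per$ lies in $\cC_0$ if and only if $(T-1)[F]=0$, and in $\cC$ if and only if $(T-1)^2[F]=0$. If $F\in\cC\setminus\cC_0$, then $(T-1)[F]$ is the class of a non-zero object of $\cC_0$.
\end{lem}
\begin{proof}
The functor $T$ fixes the objects of $\cC_0$. If $F\neq0$ is pure, a general section of $\OO_Y(H)$ gives an injection $F\into TF$ whose cokernel is a non-zero object of $\cC_0$. This proves the last claim and the two direct implications. The converses hold because $k\mapsto\chi(\cP,T^kF)$ is the Hilbert polynomial of $\Pi F$.
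\end{proof}

Let $\theta\colon\Gamma\to\ZZ$ be a homomorphism which is positive on the non-zero objects of $\cC_0$. Define the \emph{multiplicity} and the \emph{slope} by
\[
r(v)=\theta(Tv)-\theta(v),\qquad \mu(v)=\theta(v)/r(v).
\]
By the lemma, $r$ is zero on $\cC_0$ and positive on $\cC\setminus\cC_0$, and $\mu(Tv)=\mu(v)+1$. A pure object is \emph{semistable} if it has no subobject of larger slope. The \emph{slopes} of a pure object are those of its Harder-Narasimhan factors.

\begin{defn}
We call $\theta$ \emph{admissible} if Harder-Narasimhan filtrations exist, semistability is open, and the semistable objects of any given multiplicity with $0<\mu\le1$ form a bounded set.
\end{defn}

The function $\theta(F)=\chi(X,\Pi F)$ is admissible, by Simpson's results \cite[\S3]{Sim} applied to the algebra $\cA$. We allow others because we shall transport $\theta$ along equivalences.

Fix an admissible $\theta$ and an integer $\rr\ge1$. Let $\sS$ be the set of classes of semistable objects with $1\le r\le\rr$. The subset $\sS_0$ where $0<\mu\le1$ is finite, and each element of $\sS$ is uniquely of the form
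\begin{equation}\label{eq:period}
T^ku=u+k(T-1)u,\qquad u\in\sS_0,\ k\in\ZZ.
\end{equation}

\begin{lem}\label{lem:c}
There is a constant $c>0$ such that a semistable object $G$ with class in $\sS$ has $H^0(Y,G)=0$ if $\mu(G)\le-c$, and $H^1(Y,G)=0$ if $\mu(G)\ge c$.
\end{lem}
\begin{proof}
The sheaf $\Pi G$ is pure of dimension one, as its maximal zero-dimensional subsheaf is an $\cA$-submodule. Hence its summand $Rf_*G$ has no zero-dimensional subsheaves. For classes in $\sS_0$ these sheaves form a bounded family, and the claim follows by twisting.
\end{proof}

\subsection{Objects of Rank One}
Let $\cB=\langle\cC^\perp[1],\cC\rangle$ be the tilt of $\Per$ at the torsion pair $(\cC,\cC^\perp)$. It contains $\cC$ as a Serre subcategory. Let $\cR\subset\cB$ consist of the objects which are isomorphic to $\OO_Y[1]$ over the complement of a closed subset of $X$ of dimension at most one. Modifying an object of $\cR$ by a subobject, quotient or extension in $\cC$ leaves it in $\cR$.

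For $F\in\cC$, Serre duality gives
\begin{equation}\label{eq:serre}
\Ext^i(F,\OO_Y)=H^{3-i}(X,Rf_*F)^\vee,
\end{equation}
which vanishes for $i\le1$. Thus $\OO_Y[1]$ lies in $\cR$ and has no non-zero subobjects or quotients in $\cC$. Let $o$ be its class. When we evaluate $r$, or any other function on $\Gamma$, at $I\in\cR$, we mean its value at $[I]-o$.

\begin{lem}\label{lem:R}
Let $I\in\cB$ have perverse cohomology $J$ in degree $-1$ and $Q$ in degree $0$.
\begin{enumerate}
\item We have $I\in\cR$ if and only if $J$ is a subobject of $\OO_Y$ in $\Per$ with quotient $K\in\cC$. In this case there are exact sequences $K\into J[1]\onto\OO_Y[1]$ and $J[1]\into I\onto Q$ in $\cB$.
\item If $I\in\cR$, then $I$ has a largest subobject in $\cC$, and $Q$ is its largest quotient in $\cC$. Both have multiplicity at most $r(I)$.
\item If $I\in\cR$, then $\cH^i(I)=0$ for $i\neq-1,0$ and $\cH^0(I)=\cH^0(Q)$. Moreover $\Hom(\cV[1],I)=0$ if and only if $\cH^{-1}(I)$ is torsion-free.
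\item The subcategories $\cB$, $\cC$ and $\cR$ are open.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The sheaf $\Pi\OO_Y$ is Cohen-Macaulay, because its Grothendieck dual $Rf_*\cP$ is a sheaf. Let $j$ be the inclusion of an open subset of $X$, with complement of dimension at most one, over which $J\cong\OO_Y$. Since $J\in\cC^\perp$, we get an inclusion of $\cA$-modules $\Pi J\subset j_*j^*\Pi J\cong\Pi\OO_Y$. The rest is clear.

(2) If $S\subset I$ lies in $\cC$, then $S\cap J[1]\subset K$. So $S$ is an extension of a subobject of $Q$ by a subobject of $K$, and ascending chains of such $S$ stabilise. The claim about $Q$ follows from $\Hom(J[1],\cC)=0$. Finally $r(I)=r(K)+r(Q)$.

(3) As $J$ is a subobject of $\OO_Y\in\cU$, it is a sheaf. This gives the first two claims and an exact sequence of sheaves $J\into\cH^{-1}(I)\onto\cH^{-1}(Q)$. Let $U\in\cU$ be a subsheaf of the torsion subsheaf of $\cH^{-1}(I)$. It maps to zero in $\cH^{-1}(Q)\in\cV$, so it lies in $J$. The composite $U\to J\to\OO_Y$ vanishes, and the second arrow is injective in $\Per$, so $U=0$. Hence the torsion subsheaf of $\cH^{-1}(I)$ lies in $\cV$. Since $\Hom(\cV[1],I)=\Hom(\cV,\cH^{-1}(I))$ and $\cV$ consists of torsion sheaves, we are done.

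(4) By \cite[Appendix A]{AB}, the tilt of $\Coh(X)$ at a torsion pair is open whenever the two halves of the pair are open in flat families. This holds for the torsion classes of sheaves of dimension at most one and of dimension at most two. Now $I\in\cB$ exactly when $\Pi I$ lies in the first of these tilts, and $I\in\cC$ exactly when $\Pi I$ is a sheaf of dimension at most one. An object $I\in\cB$ lies in $\cR$ exactly when $\Pi I$ also lies in the second tilt, $I$ has rank $-1$, and $\det I$ is trivial away from the exceptional locus. The determinant is locally constant in families because $H^1(Y,\OO_Y)=0$.
\end{proof}

\subsection{Extremal Contractions}
Suppose in this subsection that $f$ is \emph{extremal}, that is, of relative Picard number one. If $f$ is small, let $Y^+\to X$ be its flop, and let $\varphi\colon N_1(Y^+)\to N_1(Y)$ be dual to the strict transform of divisors. If $f$ contracts a divisor $E$, put $Y^+=Y$ and $\varphi=s_E$.

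In the second case we use a theorem of Wilson \cite{Wi97} (see also \cite{Wi99}): the curve $C=f(E)$ is smooth and $\pi\colon E\to C$ is a conic bundle, whose fibres may be reducible or non-reduced. Thus $\pi$ is flat, $R\pi_*\OO_E=\OO_C$ and $R\pi_*\omega_E=\omega_C[-1]$. The bundle $\omega_E^{-1}=\OO_E(-E)$ restricts to $\OO(1)$ on every conic. Since $R^1f_*\OO_Y(-2E)=0$ by Kawamata-Viehweg vanishing, it follows that $\OO_Y(-E)$ is generated by its sections locally over $X$.

\begin{prop}\label{prop:Phi}
There is a Fourier-Mukai equivalence $\Phi\colon D(Y^+)\to D(Y)$ such that
\begin{enumerate}
\item $\Phi(\OO_{Y^+})=\OO_Y$;
\item $\Phi$ takes $\Per(Y^+/X)$ onto $\Per(Y/X)$, for a suitable perversity on each side;
\item on numerical classes, $\Phi$ commutes with $T$ and sends $(\beta,n)$ to $(\varphi(\beta),n)$.
\end{enumerate}
\end{prop}

For divisorial $f$ the functor is a twist of the kind introduced by Horja \cite{Hor}. Compare \cite{Sze,DW,BM} for the case of irreducible fibres.

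\begin{proof}
For a flop we take Bridgeland's equivalence \cite{Br02}, which is linear over $X$ and satisfies (2). Property (1) and the action on curve classes are in \cite[\S3]{Cal}.

Suppose that $f$ contracts $i\colon E\into Y$. The functor $i_*\pi^*\colon D(C)\to D(Y)$ has right adjoint $R\pi_*i^!$. The cone of $\mathrm{id}\to i^!i_*$ is $-\otimes\omega_E[-1]$, so the cone of the unit $\mathrm{id}\to R\pi_*i^!i_*\pi^*$ is $-\otimes\omega_C[-2]$. This is an equivalence, and it is the Serre functor of $C$ shifted by $[-3]$. As $Y$ is a Calabi-Yau threefold, these two properties make $i_*\pi^*$ spherical, so the cone of the counit is an autoequivalence of $D(Y)$ \cite[\S1]{Add}. Let $\Phi$ be this autoequivalence precomposed with $-\otimes\OO_Y(-E)$. There are exact triangles
\begin{equation}\label{eq:triangle}
F(-E)\longrightarrow\Phi(F)\longrightarrow i_*\pi^*R\pi_*Li^*F .
\end{equation}

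For $F=\OO_Y(kH)$, this exhibits $\Phi(F)$ as an extension of $\OO_E(kH)$ by $\OO_Y(kH-E)$. It is not split, as $\Phi$ is an equivalence, and the space of such extensions is $H^0(\OO_E)=\CC$. So $\Phi$ fixes every $\OO_Y(kH)$, which gives (1). Applying $\Hom(\OO_Y(kH),-[j])$ for $k\ll0$, we also see that $R^jf_*\Phi(F)=0$ if and only if $R^jf_*F=0$. In particular $\Phi$ restricts to an autoequivalence of $\ker Rf_*$. By the Leray spectral sequence, a complex lies in $\ker Rf_*$ exactly when its cohomology sheaves lie in $\cN$.

Let $N\in\cN$. By relative Castelnuovo-Mumford regularity \cite[Example 1.8.24]{Laz}, $N(-E)$ is generated by its sections locally over $X$, and $R^1f_*N(-E)=0$. The pushforward to $X$ of $R\pi_*Li^*N$ is $Rf_*N(-E)[1]$, so $R\pi_*Li^*N$ is a sheaf in degree $-1$. By \eqref{eq:triangle}, $\Phi(N)$ lives in degrees $-1$ and $0$, and $\cH^0\Phi(N)$ is a quotient of $N(-E)$. This quotient is generated by sections locally over $X$ and lies in $\cN$, so it is zero. Thus $\Phi(\cN)\subset\cN[1]$. Equality holds because both sides are hearts of bounded t-structures on $\ker Rf_*$. Now \eqref{eq:per} shows that $\Phi({}^0\!\Per)={}^{-1}\!\Per$.

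By \eqref{eq:triangle} and the projection formula, $\Phi$ commutes with $T$ on classes. If $F$ has class $(\beta,n)$, then $R\pi_*Li^*F$ has rank zero and degree $E\cdot\beta$. So $\Phi(F)$ has class
\[
(\beta,\,n-E\cdot\beta)+(E\cdot\beta)(\ell_E,1)=(s_E(\beta),n).\qedhere
\]
\end{proof}

\section{Hall Algebras}\label{sec:hall}

We return to Situation \ref{sit}. In this section and the next we only consider objects of multiplicity at most $\rr$, and we discard all terms of larger multiplicity. This is consistent, since multiplicities are additive and non-negative.

\subsection{Integration}
Let $\mathrm H(\cB)$ be the motivic Hall algebra of the open heart $\cB$, as in \cite{Br12} and \cite[\S2]{To20}. It is spanned by stacks of finite type mapping to the stack of objects of $\cB$. The product $a*b$ parameterises short exact sequences with subobject in $a$ and quotient in $b$. A bounded constructible set $\cX$ of objects defines an element $1_\cX$. The identity $1_{\cX}=1_{\cX_1}*1_{\cX_2}$ holds when $\cX$ is the set of all extensions of objects of $\cX_2$ by objects of $\cX_1$, and each object of $\cX$ arises from only one subobject.

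Let $\LL$ be the class of the affine line. An element is \emph{regular} if it is a combination of varieties mapping to the stack, with coefficients in $K(\mathrm{Var}/\CC)\otimes\QQ$ localised at $\LL$ and at the classes $[\PP^n]$. A variety $V$ mapping to the objects of class $\alpha$ has integral $\int[V]=\chi(V,\nu)\,x^\alpha$, where $\nu$ is the Behrend function of the stack. This extends to regular elements by taking Euler characteristics of the coefficients. We need two theorems.

\begin{thm}[\cite{JS}, {\cite[Theorems 5.1, 5.2]{Br12}}, {\cite[\S2]{To20}}]\label{thm:poisson}
If $a,a'$ are regular of classes $\alpha,\alpha'$, then $\{a,a'\}=(a*a'-a'*a)/(\LL-1)$ is regular, and
\[
\textstyle\int\{a,a'\}=(-1)^{\chi(\alpha,\alpha')}\chi(\alpha,\alpha')\int a\cdot\int a' ,
\]
where the product on the right is that of the group ring.
\end{thm}

\begin{thm}[{\cite[Theorem 8.7]{Jo3}}, \cite{BR}; see \cite{BCR} for this formulation]\label{thm:nopoles}
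Let $\cW\subset\cC$ be open and closed under extensions and direct summands. Suppose that the objects of $\cW$ of each class form a bounded set, and that each class is a sum of classes of non-zero objects of $\cW$ in only finitely many ways. Then each homogeneous component of $(\LL-1)\log1_\cW$ is regular.
\end{thm}

If $a$ is supported on $\cR$ and $(\LL-1)a$ is regular, we put
\[
\textstyle\langle a\rangle=-x^{-o}\int(\LL-1)a\ \in\QQ[\Gamma].
\]
This applies to $a=1_\cX$ when $\cX\subset\cR$ is a bounded constructible set of objects with only scalar endomorphisms. Indeed $\cX$ is stratified by $\CC^*$-gerbes over varieties, and these are trivial because the objects have rank $-1$. We then write $\langle\cX\rangle$ for $\langle1_\cX\rangle$. The sign compensates for the stabiliser, so that ideal sheaves give the usual DT numbers.

\subsection{Words}
Let $\FF$ be the free associative $\QQ$-algebra on letters $\delta_v$, $v\in\sS$, modulo the words of multiplicity greater than $\rr$. It is graded by $\Gamma$. Define elements $\epsilon_v$ of class $v$ by
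\[
\sum_{\mu(v)=m}\epsilon_v=\log\Bigl(1+\sum_{\mu(v)=m}\delta_v\Bigr),\qquad m\in\QQ .
\]
They also generate $\FF$ freely, subject to the same truncation. An element is \emph{group-like} if it is the exponential of a Lie polynomial in the $\epsilon_v$.

Let $\iota$ be the homomorphism from $\FF$ to the Hall algebra which sends $\delta_v$ to the stack of semistable objects of class $v$. By Theorem \ref{thm:nopoles} we may write $\int(\LL-1)\iota(\epsilon_v)=j_vx^v$ with $j_v\in\QQ$. Since $T$ is an automorphism of the stack which preserves exact sequences and semistability,
\begin{equation}\label{eq:j}
j_{Tv}=j_v .
\end{equation}
We let $\FF$ act on the span of the monomials $x^w$ with $0\le r(w)\le\rr$ by
\begin{equation}\label{eq:action}
\epsilon_v\cdot x^w=(-1)^{\chi(v,w+o)}\chi(v,w+o)\,j_v\,x^{v+w}.
\end{equation}

\begin{lem}\label{lem:conj}
If $A\in\FF$ is group-like and $\langle a\rangle$ is defined, then $\langle\iota(A)*a*\iota(A)^{-1}\rangle=A\cdot\langle a\rangle$.
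\end{lem}
\begin{proof}
By Theorem \ref{thm:poisson}, when $\xi=\epsilon_v$ the integral $\langle[\iota(\xi),a]\rangle$ is defined and equals $\xi\cdot\langle a\rangle$. The Jacobi identity extends this to all Lie polynomials $\xi$. Now exponentiate.
\end{proof}

\section{Identities}\label{sec:id}

\subsection{The Plan}
The model for our argument is the pair of series $\sum_{m\ge0}y^m$ and $-\sum_{m<0}y^m$, which have the same sum. We start from a set of objects of $\cR$ which is defined by $\theta$ alone and is counted by a Laurent polynomial $L$. An ample divisor on $Y$ gives a direction $\zeta$ in which to deform $\theta$. The objects defined by $\theta+t\zeta$ are counted by $A_t\cdot L$, for an explicit element $A_t\in\FF$. As $t\to\infty$ this count converges to $\sZ(Y/X)$, once we restrict to $c_1=0$. In the limit, $\zeta$ only decides which of two expansions like the ones above is taken.

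\subsection{Pairs}
Let $(\cT,\cF)$ be a torsion pair in $\cC$. Following \cite{BCR}, put
\[
\Pair(\cT)=\{I\in\cR\mid\Hom(\cT,I)=0=\Hom(I,\cF)\}.
\]
By Lemma \ref{lem:R}, each $I\in\cR$ has a largest subobject in $\cT$ and a largest quotient in $\cF$. Removing first one and then the other gives a filtration of $I$ whose successive factors lie in $\cT$, $\Pair(\cT)$ and $\cF$.

Pairs have only scalar endomorphisms. Indeed, an endomorphism of $I$ acts as a scalar away from a curve in $X$. After subtracting this scalar its image lies in $\cC$. The image then lies in both $\cT$ and $\cF$, so it is zero.

\begin{lem}\label{lem:wc}
Let $(\cT',\cF')$ be a second torsion pair with $\cT'\subset\cT$, and let $\cW=\cT\cap\cF'$. Then, whenever both sides are defined,
\[
1_\cW*1_{\Pair(\cT)}=1_{\Pair(\cT')}*1_\cW .
\]
\end{lem}
\begin{proof}
Let $\cX$ be the set of $I\in\cR$ with $\Hom(\cT',I)=0=\Hom(I,\cF)$. It contains all the extensions parameterised by either side. Let $I\in\cX$. Its largest subobject in $\cT$ lies in $\cW$, and is the only subobject in $\cW$ with quotient in $\Pair(\cT)$. Its largest quotient in $\cF'$ lies in $\cW$, and is the only quotient in $\cW$ with kernel in $\Pair(\cT')$. So both sides equal $1_\cX$.
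\end{proof}

Choose an ample divisor $\omega$ on $Y$ which is divisible by $\rr+1$, and define functions on $\Gamma$ by
\[
\zeta(v)=-\omega\cdot H\cdot c_1(v)-r(v),\qquad \lambda(v)=\omega\cdot\ch_2(v)+\theta(v).
\]
The function $\zeta$ vanishes on $\cC_0$. On objects with $1\le r\le\rr$ it takes finitely many values, and they are non-zero integers. We have $\lambda((T-1)v)=-\zeta(v)$, so \eqref{eq:period} gives
\begin{equation}\label{eq:lambda}
\lambda(v)=-\mu(v)\zeta(v)+O(1)\qquad\text{for }v\in\sS .
\end{equation}

For an integer $t\ge0$ put $\theta_t=\theta+t\zeta$. Let $\cT_t\subset\cC$ consist of the objects all of whose non-zero quotients have $\theta_t>0$. This is a torsion class. Its complement $\cF_t$ consists of the objects all of whose subobjects have $\theta_t\le0$. (In a pure object, a subobject with $\theta_t>0$ and minimal multiplicity lies in $\cT_t$.) We also define the torsion class
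\[
\cT_\infty=\{F\in\cC\mid\cH^0(F)\in\cC_0\}.
\]
It is generated by $\cV[1]$ and $\cC_0$, so $\cF_\infty$ consists of the pure objects which are sheaves. For $0\le t\le\infty$, we call the objects of $\Pair(\cT_t)$ \emph{$t$-pairs}.

\begin{lem}\label{lem:infty}
An object $I\in\cR$ is an $\infty$-pair if and only if $\zeta<0$ on its non-zero subobjects in $\cC$, and $\zeta>0$ on its quotients in $\cC\setminus\cC_0$.
\end{lem}
\begin{proof}
It suffices to show that $\zeta<0$ on the non-zero objects of $\cF_\infty$ and $\zeta>0$ on $\cT_\infty\setminus\cC_0$. Every exceptional divisor has $\omega\cdot H\cdot E>0$, as it dominates a curve. This gives the first claim. If $F\in\cT_\infty\setminus\cC_0$, then the support of $V=\cH^{-1}(F)$ dominates a curve. As $f_*V=0$, this support is two-dimensional. So $\zeta(F)=\omega\cdot H\cdot c_1(V)-r(F)\ge(\rr+1)-\rr$.
\end{proof}

\subsection{Boundedness}
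Let $\cR_m\subset\cR$ be the set of iterated extensions of $\OO_Y[1]$ and of semistable objects with $|\mu|\le m$. It is bounded and constructible. Let $I\in\cR_m$. Considering induced filtrations, we see that a subobject $S\in\cC$ of $I$ is pure with slopes at most $m$, that a pure quotient has slopes at least $-m$, and that
\begin{equation}\label{eq:bounds}
\theta(S)\le m\rr,\qquad\theta(U)\ge-m\rr
\end{equation}
for all subobjects $S\in\cC$ and all quotients $U\in\cC$.

\begin{lem}\label{lem:constr}
For $0\le t\le\infty$, the $t$-pairs in $\cR_m$ form a constructible set.
\end{lem}
\begin{proof}
Let $t$ be finite. An object of $\cR_m$ fails to be a $t$-pair exactly when it has a subobject in $\cC$ with $\theta_t>0$, or a non-zero pure quotient with $\theta_t\le0$. The slopes of such subobjects and quotients are bounded on both sides. So they vary in a bounded family, and Chevalley's theorem applies.

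By Lemma \ref{lem:R}, an object $I\in\cR_m$ is an $\infty$-pair exactly when $\cH^{-1}(I)$ is torsion-free and $\cH^0(I)$ is supported on finitely many fibres. This is constructible by generic flatness.
\end{proof}

\begin{lem}\label{lem:zero}
All $0$-pairs lie in a single $\cR_m$.
\end{lem}
\begin{proof}
Let $I$ be a $0$-pair, with $K$ and $Q$ as in Lemma \ref{lem:R}, and let $F$ be its largest subobject in $\cC$. Then $I/F$ has no subobjects in $\cC$, so it is an extension of some $Q'\in\cC$ by $\OO_Y[1]$. By \eqref{eq:serre}, a subobject $G\subset Q'$ with $H^1(Y,G)=0$ lifts to $I/F$, and is therefore zero. By Lemma \ref{lem:c}, $Q'$ is pure with slopes less than $c$. These slopes are positive, as $Q'\in\cT_0$.

The object $F$ is pure with slopes at most zero. Its subobject $K$ is a quotient of $\OO_Y$ in $\Per$, so the slopes of $K$ exceed $-c$. Also $\theta(Q)\ge0$. Hence
\[
\theta(F)=\theta(K)+\theta(Q)-\theta(Q')\ge-2c\rr ,
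\]
and the slopes of $F$ lie in $[-2c\rr,0]$.
\end{proof}

In particular $L:=\langle\Pair(\cT_0)\rangle$ is a Laurent polynomial. It does not depend on $\omega$.

\begin{prop}\label{prop:limit}
Fix $M$. There is an $m$ such that, for all $0\le t\le\infty$, every $t$-pair with $\lambda\le M$ lies in $\cR_m$. For all sufficiently large $t$, the $t$-pairs in $\cR_m$ are exactly the $\infty$-pairs in $\cR_m$.
\end{prop}
\begin{proof}
Filter a $t$-pair $I$ by a subobject $S\in\cT_0$, a $0$-pair, and a quotient $U\in\cF_0$. Both $S$ and $U$ are pure.

Let $S_1\subset\dots\subset S_a=S$ be the Harder-Narasimhan filtration, with slopes $\mu_1>\dots>\mu_a>0=:\mu_{a+1}$. Since $\theta(S_i)>0$ and $I$ is a $t$-pair, $\zeta(S_i)\le-1$. By \eqref{eq:lambda} and summation by parts,
\[
\lambda(S)=-\sum_i(\mu_i-\mu_{i+1})\zeta(S_i)+O(1)\ge\mu_1+O(1).
\]
Let $\mu'_0:=0\ge\mu'_1>\dots>\mu'_b$ be the slopes of $U$, and let $U_i$ be its quotient with slopes $\mu'_i,\dots,\mu'_b$. Then $\theta(U_i)\le0$, so $\zeta(U_i)\ge1$, and
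\[
\lambda(U)=\sum_i(\mu'_{i-1}-\mu'_i)\zeta(U_i)+O(1)\ge|\mu'_b|+O(1).
\]
The constants do not depend on $I$ or $t$. Together with Lemma \ref{lem:zero}, this proves the first claim.

Let $t>m\rr$ and $I\in\cR_m$. By \eqref{eq:bounds}, the inequalities defining $t$-pairs hold automatically for subobjects with $\zeta<0$ and for quotients with $\zeta\ge0$. The remaining inequalities become stronger as $t$ grows. By Lemma \ref{lem:infty}, they hold for all $t$ exactly when $I$ is an $\infty$-pair. So the $t$-pairs in $\cR_m$ which are not $\infty$-pairs form a decreasing sequence of bounded constructible sets with empty intersection. As $\CC$ is uncountable, these sets are eventually empty.
\end{proof}

\subsection{Crossing the Walls}
For a word $\delta_{v_1}\cdots\delta_{v_n}$ write $\mu_i=\mu(v_i)$, $\mu_{n+1}=0$ and $w_i=v_1+\dots+v_i$. Define
\begin{align*}
A_t&=\sum\ \prod_{i=1}^n\bigl(\II(\mu_i>\mu_{i+1})-\II(\theta_t(w_i)>0)\bigr)\ \delta_{v_1}\cdots\delta_{v_n},\\
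A_\infty&=\sum\ \prod_{i=1}^n\bigl(\II(\mu_i>\mu_{i+1})-\II(\zeta(w_i)>0)\bigr)\ \delta_{v_1}\cdots\delta_{v_n}.
\end{align*}
The sums run over all words, including the empty one. The coefficients are a form of Joyce's wall-crossing coefficients \cite{Jo4}.

\begin{lem}\label{lem:A}
For finite $t\ge1$, the sum $A_t$ is finite. For each $M$, only finitely many words with $\lambda\le M$ occur in $A_\infty$, and $A_t$ agrees with $A_\infty$ on all words with $\lambda\le M$ once $t$ is large.
\end{lem}
\begin{proof}
Take a word which occurs in $A_t$ or in $A_\infty$, and put $m=\max|\mu_i|$. By \eqref{eq:lambda}, the value of $\lambda$ on it differs by a bounded amount from
\[
\Lambda=-\sum\mu_i\zeta(v_i)=-\sum(\mu_i-\mu_{i+1})\zeta(w_i).
\]
If the word occurs in $A_\infty$, each product $(\mu_i-\mu_{i+1})\zeta(w_i)$ is non-positive, so $\Lambda\ge m$.

If it occurs in $A_t$, each product $(\mu_i-\mu_{i+1})\theta_t(w_i)$ is non-positive. Summing by parts gives
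\[
m^2\le\sum r(v_i)\mu_i^2\le t\Lambda .
\]
As $\Lambda=O(m)$, this bounds $m$ in terms of $t$, so $A_t$ is finite. When $t\le m\rr$, it also gives $\Lambda\ge m/\rr$. When $t>m\rr$, the numbers $\theta_t(w_i)$ and $\zeta(w_i)$ have the same sign, so the word has the same coefficient in $A_t$ and $A_\infty$, and $\Lambda\ge m$.

Thus $\lambda\le M$ bounds $m$ independently of $t$. The comparison of signs then proves the last claim.
\end{proof}

\begin{prop}\label{prop:wc}
For $1\le t\le\infty$ we have $\langle\Pair(\cT_t)\rangle=A_t\cdot L$.
\end{prop}
\begin{proof}
By Proposition \ref{prop:limit} and Lemma \ref{lem:A}, it suffices to treat finite $t$. Choose $s$ larger than $t\max|\zeta|$ and larger than all the slopes which occur in $A_t$. Let $\cF'$ be the category of pure objects with slopes at most $s$, and let $\cT'$ be the corresponding torsion class. For $\tau\in\{0,t\}$ we have $\cT'\subset\cT_\tau$. Put $\cW_\tau=\cT_\tau\cap\cF'$.

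The objects of $\cW_\tau$ have slopes in $[-s,s]$. By Lemma \ref{lem:zero} and the filtration used in Proposition \ref{prop:limit}, the sets $\Pair(\cT')$ and $\Pair(\cT_t)$ lie in some $\cR_m$. So all these sets are bounded. They are constructible by the argument of Lemma \ref{lem:constr}, and so is $\cF_\tau$ in each class. Applying Lemma \ref{lem:wc} twice, we obtain
\[
1_{\Pair(\cT_t)}=B*1_{\Pair(\cT_0)}*B^{-1},\qquad B=1_{\cW_t}^{-1}*1_{\cW_0}.
\]
By Lemma \ref{lem:conj}, it remains to show that $A_t$ is group-like and that $\iota(A_t)=B$.

We work with infinite sums of words whose letters have slope at most $s$. There are finitely many such words in each class, so products and the map $\iota$ make sense. Let $a$ be the sum of the words with $s\ge\mu_1>\dots>\mu_n$. It is an ordered product of exponentials of sums of the $\epsilon_v$, hence the exponential of a Lie series.

There is a factorisation $a=a^+_\tau a^-_\tau$, where $a^+_\tau-1$ involves only classes with $\theta_\tau>0$, and $a^-_\tau-1$ only non-zero classes with $\theta_\tau\le0$. It is constructed by induction on the multiplicity, using the Baker-Campbell-Hausdorff formula, and both factors are exponentials of Lie series. Such a factorisation is unique, here and in the Hall algebra. Indeed, if $b^+b^-$ is another, then $(b^+)^{-1}a^+_\tau=b^-(a^-_\tau)^{-1}$ satisfies both conditions and so equals $1$.

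Harder-Narasimhan filtrations and the torsion pair $(\cT_\tau,\cF_\tau)$ give $\iota(a)=1_{\cF'}=1_{\cW_\tau}*1_{\cF_\tau}$. By uniqueness, $\iota(a^+_\tau)=1_{\cW_\tau}$. So we need only check that $(a^+_t)^{-1}a^+_0=A_t$.

Put $\xi_i=\II(\mu_i>\mu_{i+1})$, $\eta_i=\II(\theta_t(w_i)>0)$ and $e_i=\xi_i-\eta_i$. We have the telescoping identity
\begin{equation}\label{eq:tele}
e_1\cdots e_k=\xi_1\cdots\xi_k-\sum_{j=1}^ke_1\cdots e_{j-1}\,\eta_j\,\xi_{j+1}\cdots\xi_k .
\end{equation}
Let $b$ have constant term $1$ and coefficient $-e_1\cdots e_{n-1}\eta_n$ on each word of length $n\ge1$. Then $b-1$ involves only classes with $\theta_t>0$. The coefficients of $a$ are $\xi_1\cdots\xi_{n-1}$. By \eqref{eq:tele} with $k=n-1$, those of $ba$ are $e_1\cdots e_{n-1}(1-\eta_n)$. So $ba-1$ involves only classes with $\theta_t\le0$, and $b=(a^+_t)^{-1}$. The coefficients of $a^+_0$ are $\xi_1\cdots\xi_n$. By \eqref{eq:tele} with $k=n$, those of $ba^+_0$ are $e_1\cdots e_n$, as required.
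\end{proof}

\begin{prop}\label{prop:rational}
The series $A_\infty\cdot L$ is rational. Its denominator can be taken to be a product of binomials $1-x^{b}$ with $0\neq b\in(T-1)\Gamma$. Its sum $\Omega$ is determined by $\Gamma$, $T$, $\theta$, $\sS$, the numbers $j_v$, the pairing $\chi(v,w+o)$ and the polynomial $L$. In particular it does not depend on $\zeta$.
\end{prop}
\begin{proof}
Fix a monomial $x^w$ of $L$ and classes $u_1,\dots,u_n\in\sS_0$. There are finitely many such choices, so it suffices to treat the contribution of the words with $v_i=T^{k_i}u_i$, as $(k_i)$ runs over $\ZZ^n$.

Set $k_{n+1}=0$ and $\mu(u_{n+1})=0$. We take as new coordinates on $\ZZ^n$ the integers
\[
m_i=k_i-k_{i+1}-\II\bigl(\mu(u_i)\le\mu(u_{i+1})\bigr).
\]
Then $\mu_i>\mu_{i+1}$ exactly when $m_i\ge0$. The numbers $\eta_i=\II(\zeta(w_i)>0)$ do not depend on $m=(m_i)$, since $\zeta$ is invariant under $T$.

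Put $b_i=(T-1)(u_1+\dots+u_i)$. It is non-zero, because $\theta(b_i)>0$. The class of the word is $\sum m_ib_i$ plus a constant. The expression of $\delta_{T^ku}$ in terms of the $\epsilon_v$ is obtained from that of $\delta_u$ by applying $T^k$ to all indices. So \eqref{eq:period}, \eqref{eq:j} and \eqref{eq:action} show that
\[
\delta_{v_1}\cdots\delta_{v_n}\cdot x^w=P(m)\,x^{w'+\sum m_ib_i},
\]
where $w'$ is constant and $P$ is a polynomial on each coset of $2\ZZ^n$. Our contribution is therefore $x^{w'}$ times the series
\begin{equation}\label{eq:orthant}
\sum_{m\in\ZZ^n}P(m)\prod_{i=1}^n\bigl(\II(m_i\ge0)-\eta_i\bigr)y_i^{m_i}
\end{equation}
evaluated at $y_i=x^{b_i}$. The substitution is legitimate by Lemma \ref{lem:A}.

Suppose first that $n=1$. For large $d$ we have $(1-y^2)^d\sum_{m\in\ZZ}P(m)y^m=0$. So $(1-y^2)^d$ times \eqref{eq:orthant} is the same series for $\eta=0$ and $\eta=1$. Its exponents are then bounded on both sides, so it is a Laurent polynomial. In general $P$ is a finite sum of products of such functions of one variable. Hence $\prod(1-y_i^2)^d$ times \eqref{eq:orthant} is a Laurent polynomial which does not depend on the $\eta_i$.
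\end{proof}

\subsection{Main Identity}
We now bring in ideal sheaves. The next identity is the form, in our category, of the formula of Bryan and Steinberg \cite{BS}. Compare also \cite{Cal,BCR}.

\begin{prop}\label{prop:BS}
The part of $\langle\Pair(\cT_\infty)\rangle$ with $c_1=0$ equals $\sZ(Y/X)$, up to terms of multiplicity greater than $\rr$.
\end{prop}
\begin{proof}
Throughout the proof we restrict to classes with $c_1=0$. By Lemma \ref{lem:R}, an object of $\Pair(\cV[1])$ is $G[1]$ for a torsion-free sheaf $G$ of rank one. The determinant of $G$ is given by a numerically trivial exceptional divisor, which is zero by the negativity lemma. So $G=I_Z$ with $\dim Z\le1$. Conversely, $I_Z[1]$ is an extension of $\OO_Y[1]$ by $\OO_Z\in\cC$, and it lies in $\Pair(\cV[1])$ by the same lemma. The stack of these objects is the product of the Hilbert scheme with $B\CC^*$, so $\langle\Pair(\cV[1])\rangle=\DT(Y)$.

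We apply Lemma \ref{lem:wc} to $\cV[1]\subset\cT_\infty$. Here $\cW=\cU\cap\cC_0$. Its non-zero objects have $\omega\cdot\ch_2\ge0$ and $\theta>0$, so they have $\lambda>0$, and only finitely many classes satisfy $\lambda\le M$. The objects of a given class form a bounded set, because all their quotient sheaves have $H^1=0$ and hence $\chi\ge0$. With Proposition \ref{prop:limit}, this shows that
\[
1_{\Pair(\cV[1])}=1_\cW*1_{\Pair(\cT_\infty)}*1_\cW^{-1}
\]
holds in the Hall algebra completed with respect to $\lambda$. It also shows that Theorem \ref{thm:nopoles} applies to $\cW$.

For curve classes $v=(\beta,n)$ and $w$ we have $\chi(v,w+o)=n$, which does not depend on $w$. By Theorem \ref{thm:poisson}, conjugation by $1_\cW$ therefore multiplies integrals by a fixed series of multiplicity zero. To identify this series, we look at the terms with $r=0$. An $\infty$-pair with $r=0$ has $K=0$ and $Q\in\cC_0$. It splits by \eqref{eq:serre}, so it is $\OO_Y[1]$, which contributes $1$. The series is thus $\DT_{\exc}(Y/X)$.
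\end{proof}

\begin{thm}\label{thm:main}
In Situation \ref{sit}, each $\sZ_h(Y/X)$ is rational, with a denominator as in Theorem \ref{thmA}. If $f$ is extremal, then $\varphi$ takes the sum of $\sZ_h(Y^+/X)$ to the sum of $\sZ_h(Y/X)$.
\end{thm}
\begin{proof}
The class $(\beta,n)$ has multiplicity $(H\cdot\beta)\,\theta(0,1)$, and $\theta(0,1)>0$. Choose $\rr\ge h\,\theta(0,1)$. By Propositions \ref{prop:wc} and \ref{prop:BS}, $\sZ_h(Y/X)$ is the part of $A_\infty\cdot L$ with $c_1=0$ and $r=h\,\theta(0,1)$. An element $(T-1)v$ has $c_1=0$ and $r=0$, and its curve class $H\cdot c_1(v)$ is an integral combination of the $\ell_E$. So Proposition \ref{prop:rational} gives the first claim. It also shows that the sum of $\sZ_h(Y/X)$ is the corresponding part of $\Omega$, for either perversity and any admissible $\theta$.

Let $\Phi$ be as in Proposition \ref{prop:Phi}. It induces an isomorphism between the stacks of complexes on $Y^+$ and $Y$. By Lemmas \ref{lem:T} and \ref{lem:R}(1), it matches up the categories $\cC_0$, $\cC$, $\cB$ and $\cR$ on the two sides. Choose an admissible $\theta^+$ on $Y^+$ and use $\theta=\theta^+\circ\Phi^{-1}$ on $Y$, which is then admissible as well. Now $\Phi$ preserves semistable objects, $0$-pairs, Euler forms, Hall products and Behrend functions. So it identifies all the data listed in Proposition \ref{prop:rational}, and $\Phi(\Omega^+)=\Omega$. The claim follows because $\Phi$ acts on curve classes by $\varphi$.
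\end{proof}

\subsection{Conclusion}
It remains to pass from extremal contractions to general ones. Suppose that $f$ factors through an extremal contraction $f'\colon Y\to X'$, and let $Y^+$ and $\varphi$ be attached to $f'$. Flops preserve smoothness \cite{Kol} and do not change the set of exceptional divisors, so $Y^+\to X$ is again as in Situation \ref{sit}.

\begin{lem}\label{lem:step}
The map $\varphi$ takes the sum of $\sZ_h(Y^+/X)$ to the sum of $\sZ_h(Y/X)$.
\end{lem}
\begin{proof}
Let $H'$ be the pullback of a very ample divisor on $X'$. In the ring of Laurent polynomials, invert all the non-zero elements which involve only $q$ and the $z^\beta$ with $f'_*\beta=0$. The resulting ring is graded by $H'\cdot\beta$. Let $\mathbb K$ be its completion. Consider the series whose $H'$-homogeneous parts are all rational with denominators of this kind. They form a ring, and summing each part defines a homomorphism $\sigma$ from this ring to $\mathbb K$. The denominators have $H$-degree zero, so $\sigma$ commutes with extracting the part of a given $H$-degree. The same applies to $Y^+$. We identify variables via $\varphi$, which preserves both degrees.

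Theorem \ref{thm:main} gives $\sigma\sZ(Y/X')=\sigma\sZ(Y^+/X')$. The part of $\sZ(Y/X')$ of $H$-degree zero is the series $\DT_{\exc}(Y/X)/\DT_{\exc}(Y/X')$. It equals $1$ in $H'$-degree zero, so it is invertible in our ring. Dividing $\sZ(Y/X')$ by it yields $\sZ(Y/X)$. Hence $\sigma\sZ_h(Y/X)=\sigma\sZ_h(Y^+/X)$. Finally, write $D\,\sZ_h(Y/X)=P$ and $D^+\sZ_h(Y^+/X)=P^+$ with Laurent polynomials. Applying $\sigma$ gives $D^+P=DP^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Only the invariance under each $s_E$ is left. Run the minimal model program for $(Y,\varepsilon E)$ over $X$, with $\varepsilon>0$ small \cite{KoM}. By the negativity lemma, the transform of $E$ is never nef over $X$. Threefold flops terminate, so after finitely many flops we reach a model $Y'$ with an extremal contraction over $X$ whose exceptional divisor is the transform $E'$ of $E$.

The flops take place over finitely many points of $X$. So the identification $N_1(Y')=N_1(Y)$ takes $\ell_{E'}$ to $\ell_E$, and $s_{E'}$ to $s_E$. (This also shows that $E\cdot\ell_E=-2$.) Apply Lemma \ref{lem:step} to each flop, and then to the contraction of $E'$.
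\end{proof}

Write $\log\DT(Y)=\sum_\beta F_\beta(q)z^\beta$. For $\beta\neq0$, the series $F_\beta$ is a rational function of $q$ and agrees with its analogue for stable pairs \cite{Br11}. By Pardon's theorem \cite{Par}, the substitution $q=-e^{iu}$ turns it into $\sum_g\GW_{g,\beta}u^{2g-2}$. The Gopakumar-Vafa invariants are defined by
\begin{equation}\label{eq:gv}
\sum_{g,\,\beta\neq0}\GW_{g,\beta}u^{2g-2}z^\beta=\sum_{g,\,\beta\neq0}\ \sum_{k\ge1}\frac{n_{g,\beta}}k\Bigl(2\sin\frac{ku}2\Bigr)^{2g-2}z^{k\beta}.
\end{equation}

\begin{cor}\label{cor:gw}
For all $g\ge0$ and $h>0$, the series
\[
\sum_{H\cdot\beta=h}\GW_{g,\beta}z^\beta\qquad\text{and}\qquad\sum_{H\cdot\beta=h}n_{g,\beta}z^\beta
\]
are rational, and their sums are invariant under $W$.
\end{cor}
\begin{proof}
The series $F_h=\sum_{H\cdot\beta=h}F_\beta z^\beta$ is a homogeneous part of $\log\sZ(Y/X)$, hence a polynomial in $\sZ_1,\dots,\sZ_h$. So $DF_h=P$, with $P/D$ invariant under $W$. The coefficient of each $z^\beta$ in this equation is an identity of rational functions, so we may substitute $q=-e^{iu}$. Then $D=u^a(D_0+D_1u+\cdots)$, where the $D_i$ are Laurent polynomials in $z$ and $D_0\neq0$.

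Let $F_{g,h}(z)$ be the first series in the statement. Comparing powers of $u$ expresses $D_0F_{g,h}$ in terms of Laurent polynomials and the $F_{g',h}$ with $g'<g$. By induction $F_{g,h}$ is rational, and its sum is the coefficient of $u^{2g-2}$ in the expansion of $P/D$. This coefficient is invariant. By \eqref{eq:gv}, the second series is a finite linear combination of the $F_{g',h/k}(z^k)$.
\end{proof}

\section{The Genus of the Singular Curve}\label{sec:poles}

Suppose that $f$ is extremal and contracts the conic bundle $\pi\colon E\to C$. When $C\cong\PP^1$ we exhibit an infinite sequence of non-zero invariants. In this case write $G(k)=G\otimes\pi^*\OO_{\PP^1}(k)$ for a sheaf $G$ on $E$, and put $L_k=\omega_E^{-1}(k)$. For $k\gg0$, this bundle has sections and no higher cohomology. Let $\beta_k$ be the class of a curve $B\in|L_k|$. Then $h=H\cdot\beta_k$ is twice the degree of $C$, and Serre duality gives
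\[
\chi(\OO_B)=1-\chi(\omega_E(-k))=1-\chi(\OO_E(k))=-k .
\]

\begin{prop}\label{prop:pole}
Suppose that $C\cong\PP^1$. For $k\gg0$, the Hilbert scheme $\Hilb_Y(\beta_k,-k)$ is the projective space $|L_k|$. In particular $\DT_Y(\beta_k,-k)\neq0$.
\end{prop}
\begin{proof}
Let $Z\subset Y$ have class $(\beta_k,-k)$. We first describe $Z$ over the generic point $\eta$ of $C$. Since $\OO_Z\in\cU$, we have $\chi(f_*\OO_Z)=-k$. The image of $\OO_X\to f_*\OO_Z$ is the structure sheaf of a subscheme of dimension at most one and degree at most $h$. Its Euler characteristic is bounded below independently of $k$. So for $k\gg0$ the cokernel has negative Euler characteristic. As it is supported on $C$, it is non-zero at $\eta$.

By degree, $f_*\OO_Z$ has length at most two at $\eta$. So the image and the cokernel both have length one there, and $f(Z)$ contains no other curve. The ideal $f_*\OO_Y(-E)$ of $C$ generates $\OO_Y(-E)$. Hence, over $\eta$, the scheme $Z$ is a subscheme of length two of the integral conic $E_\eta$. It is therefore the intersection of $E_\eta$ with a line, and its ideal sheaf is isomorphic to $\omega_{E_\eta}$.

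It follows that the image of $I_Z\to\OO_E$ is isomorphic to $I_{Z_1}\otimes\omega_E(j)$, for some $j$ and some $Z_1\subset E$ supported on finitely many fibres. Lowering $j$, we may assume that $Z_1$ contains no whole fibre. The kernel of $I_Z\to\OO_E$ is $I_{Z_2}(-E)$, where $Z_2\subset Y$ is supported on finitely many fibres of $f$. The ideal sheaf of $B\in|L_k|$ is an extension of $\omega_E(-k)$ by $\OO_Y(-E)$. Comparing its class with that of $I_Z$, we find
\[
[\OO_{Z_1}(E)]+[\OO_{Z_2}(-E)]=(j+k)\,(\ell_E,-1).
\]
The function $(\beta,n)\mapsto2n-E\cdot\beta$ vanishes on the right-hand side. So
\begin{equation}\label{eq:psi}
\bigl(2\chi(\OO_{Z_1})+E\cdot[Z_1]\bigr)+\bigl(2\chi(\OO_{Z_2})-3E\cdot[Z_2]\bigr)=0 .
\end{equation}

If $Z_2\neq\emptyset$, the second bracket is positive, because $H^1(\OO_{Z_2})=0$ and $-E$ is $f$-ample. For the first bracket, filter $\OO_{Z_1}$ by the powers of local parameters on $C$. Each non-zero graded piece is the structure sheaf of a proper closed subscheme of a conic. Such a piece has $\chi\ge1$ and degree at most one with respect to $-E$. So the first bracket is positive if $Z_1\neq\emptyset$. By \eqref{eq:psi}, both $Z_1$ and $Z_2$ are empty and $j=-k$. Thus $Z\in|L_k|$.

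It remains to compare tangent spaces. The normal bundle of $Z$ in $Y$ is an extension of $\omega_E|_Z$ by $L_k|_Z$. We have $H^0(\omega_E|_Z)=0$, since $H^0(\omega_E)=0$ and $H^1(\omega_E\otimes L_k^{-1})=H^1(L_k)^\vee=0$. Also $h^0(L_k|_Z)=\dim|L_k|$, since $H^1(\OO_E)=0$. So the Hilbert scheme is smooth and equal to $|L_k|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By \eqref{eq:gv} and exponentiation, condition (2) holds exactly when each $\sZ_h(Y/X)$ involves only finitely many $\beta$.

(1)$\Rightarrow$(2). When $C$ has positive genus, Wilson \cite{Wi92,Wi99} shows that $E$ disappears on a general small deformation of $Y$: there, the contraction defined by $H$ is small or an isomorphism. The series $\sZ_h$ do not change under deformation. For a contraction with no exceptional divisors, Theorem \ref{thmA} gives a denominator which involves only $q$. So only finitely many $\beta$ occur.

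(2)$\Rightarrow$(1). If $\sZ_h$ involves finitely many $\beta$, its exponents of $q$ are bounded below. The exponents of $q$ in $\DT_{\exc}(Y/X)$ are non-negative, as a subscheme supported on fibres has $H^1(\OO_Z)=0$. So the exponents of $q$ in the degree $h$ part of $\DT(Y)$ are bounded below. By Proposition \ref{prop:pole}, $C$ is not rational.

(2)$\Rightarrow$(3). A Laurent polynomial is its own sum, so this follows from Corollary \ref{cor:gw}.

(3)$\Rightarrow$(2). Let $\omega$ be ample. The linear function $\beta\mapsto\omega\cdot(\beta+s_E\beta)$ vanishes on $\ell_E$, so it is pulled back from $X$. It is therefore bounded on effective classes of a given $H$-degree. If $n_{g,\beta}\neq0$, then both $\beta$ and $s_E\beta$ are effective. So $\omega\cdot\beta$ is bounded, and there are finitely many such $\beta$.
\end{proof}

\end{document}
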